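\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[defn]{Remark}

\begin{document}

\title[Minimal hypersurfaces for arbitrary metrics]{Minimal hypersurfaces for arbitrary metrics\\ on closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

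\begin{abstract}
Let $g$ be any Riemannian metric on a closed hyperbolic manifold of dimension at least three. We show that almost every round sphere at infinity bounds exactly one area-minimizing hypersurface. Every non-periodic sphere has width zero, and all minimizers with non-periodic boundary equidistribute to one measure determined by $g$. Gromov's foliated Plateau problem has a unique measurable solution, although in general there is no foliation. In dimension three, we prove that nearly Fuchsian surfaces which equidistribute for the hyperbolic metric have least area representatives with a canonical limiting distribution for every metric. No curvature or smallness assumption is made.
\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $M=X/\Gamma$ is a closed orientable manifold of dimension $n+1\geq3$ with a metric $g_h$ of curvature $-1$. Here $X$ is the ball model of hyperbolic space, with distance $d_h$, volume $\vol_h$, unit tangent bundle $SX$ and ideal boundary $S^n$. Let
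\[ \B=\{B(p,r): p\in S^n,\ 0<r<\pi\} \]
be the space of open round balls in $S^n$. A ball $B$ is the ideal boundary of an open half-space $H_B$, which is bounded by a hyperplane $P_B$. We write $\pi_B:X\to P_B$ for the nearest point projection, and $\rho_B$ for the signed distance to $P_B$, positive in $H_B$. We call $B$ \emph{periodic} if its stabilizer in $\Gamma$ acts cocompactly on $P_B$.

Each $v\in SX$ is an outer normal of exactly one half-space $H_{B(v)}$. Let $\lambda$ be the M\"obius invariant measure on $\B$, scaled so that $d\lambda(B)\,d\vol_{P_B}$ descends to the Liouville probability measure on $SM$.

Now let $g$ be an arbitrary smooth Riemannian metric on $M$, lifted to $X$. A \emph{minimizer} is a set $E\subset X$ whose boundary has least $g$-area under all compactly supported modifications. A set $E$ \emph{spans} an open set $\Omega\subset S^n$ if $E$ accumulates at infinity only in $\overline\Omega$, and $X-E$ only in $S^n-\Omega$. Put
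\[ \M(B):=\{\text{minimizers spanning }B\},\qquad \M:=\bigcup_{B\in\B}\M(B), \]
with the $L^1_{loc}$ topology. Let $V_E$ be the $g$-area measure of $\partial E$, lifted to $SX$ by the outer $g_h$-unit normal.

On a surface, the corresponding objects are the minimal geodesics of Morse \cite{morse}. Schr\"oder \cite{S1} proved that almost every pair of ideal points is joined by only one of them. He asked whether all non-periodic directions have width zero, and confirmed this in \cite{S2}. These arguments use that a geodesic separates the plane. We keep this property and pass to hypersurfaces. The corresponding questions for geodesics in higher dimensions are not addressed here.

For hypersurfaces the subject goes back to Gromov's foliated Plateau problem \cite{gromov}. If $g$ is close to $g_h$, the minimal hypersurfaces spanning round spheres form a foliation of the Grassmann bundle which is conjugate to the totally geodesic one. The theorems of Ratner and Shah then carry over. In dimension three, Lowe \cite{lowe} continued this foliation along certain paths of negatively curved metrics and deduced equidistribution of closed minimal surfaces. He also found negatively curved metrics for which the foliation does not exist. Alvarez, Lowe and Smith \cite{ALS} reach all negatively curved metrics, but replace minimal surfaces by surfaces of constant extrinsic curvature. We show that the dynamical conclusions survive for minimal hypersurfaces and for every metric, whether or not a foliation exists.

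\begin{lemma}[Bounding minimizers]\label{bounding}
For each $B\in\B$ there are $E_B^0,E_B^1\in\M(B)$ such that $E_B^0\subset E\subset E_B^1$ for all $E\in\M(B)$.
\end{lemma}

Put $\Gap(B):=E^1_B-\overline{E^0_B}$. We call $B$ \emph{exceptional} if $\M(B)$ has more than one element. Otherwise we denote its element by $E_B$.

\begin{thm}[Uniqueness]\label{unique}
The exceptional balls $B(p,r)$ lie on countably many graphs $r=f(p)$ of $1$-Lipschitz functions on $S^n$. In particular they form a $\lambda$-null set.
\end{thm}

\begin{defn}
The $\Gamma$-invariant measure $\int V_{E_B}\,d\lambda(B)$ descends to a finite measure $V_g$ on $SM$. Its total mass is denoted by $\A(g)$.

Given $B\in\B$ and $o\in P_B$, let $D_R\subset P_B$ be the ball of radius $R$ about $o$, and let $Z_R:=\pi_B^{-1}(D_R)$. The \emph{width} of $B$ is
\[ w(B):=\limsup_{R\to\infty}\frac{\vol_h(\Gap(B)\cap Z_R)}{\vol D_R}. \]
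\end{defn}

The statements below hold for any choice of $o$. Let $\M_*$ be the closure in $\M$ of the set of all $E_B$ with $B$ non-exceptional.

\begin{thm}[Non-periodic spheres]\label{nonperiodic}
Let $B$ be any non-periodic ball and let $E\in\M(B)$.
\begin{enumerate}
\item We have $w(B)=0$.
\item The part of $V_E$ over $Z_R$, projected to $SM$ and divided by $\vol D_R$, converges weakly to $V_g$ as $R\to\infty$.
\item The closure of $\Gamma E$ contains $\M_*$. It equals $\M_*$ if $E$ is a bounding minimizer.
\end{enumerate}
\end{thm}

\begin{prop}[Periodic spheres]\label{periodic}
A periodic ball has positive width if and only if it is exceptional. For each $\e>0$, only finitely many $\Gamma$-orbits of balls have width at least $\e$.
\end{prop}

A \emph{family} is a $\Gamma$-invariant measurable subset of $\B\times X$ whose slices $A_B$ have locally finite perimeter and satisfy $\{\rho_B>L\}\subset A_B\subset\{\rho_B\geq-L\}$, with $L$ independent of $B$. Its \emph{mean area} is the total mass of $\int V_{A_B}\,d\lambda(B)$ on $SM$.

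\begin{thm}[The foliated Plateau problem]\label{plateau}\
\begin{enumerate}
\item Every family has mean area at least $\A(g)$. Equality holds only if $A_B=E_B$ for almost all $B$.
\item The measure $V_g$ depends continuously on $g$, and along any smooth path of metrics
\[ \frac{d}{dt}\A(g_t)=\frac12\int_{SM}\tr_{g_t}\big(\dot g_t|_{v^\perp}\big)\,dV_{g_t}(v). \]
\item Every $\Gamma$-invariant Radon measure on $\M$ is the sum of a multiple of $\int\delta_{E_B}\,d\lambda(B)$ and a measure carried by minimizers spanning periodic balls.
\end{enumerate}
\end{thm}

We turn to closed surfaces. Let $\Q\supset\B$ be the space of images of a hemisphere under $2$-quasiconformal homeomorphisms of $S^n$. Convergence in $\Q$ means Hausdorff convergence of closures and of complements. Write $\Hull(\Omega)\subset X$ for the convex hull of $\partial\Omega$. A subgroup $\Pi\leq\Gamma$ is \emph{$K$-quasi-Fuchsian} if it preserves a $K$-quasiconformal image $\Omega$ of a hemisphere and acts cocompactly on $\Hull(\Omega)$.

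\begin{defn}
A sequence $(\Pi_k,\Omega_k)$ of $K_k$-quasi-Fuchsian subgroups with $K_k\to1$ is \emph{equidistributed} if there are $a_k>0$ such that
\[ \lambda_k:=\frac1{a_k}\sum_{\tau\in\Gamma/\Pi_k}\delta_{\tau\Omega_k}\longrightarrow\lambda\qquad\text{vaguely on }\Q. \]
\end{defn}

This notion does not involve $g$. If $M$ has no closed totally geodesic hypersurface, every sequence with $K_k\to1$ is equidistributed (Lemma \ref{automatic}). For $n=2$, equidistributed sequences always exist, by the construction of Kahn and Markovi\'c \cite{KM}; see \cite{labourie,MN}. Their least area representatives are among the surfaces counted by Calegari, Marques and Neves \cite{CMN}.

\begin{thm}[Least area surfaces]\label{surfaces}
Let $n=2$. For every metric $g$ there is a finite non-zero measure $V_g'$ on $SM$ with the following property. Let $(\Pi_k)$ be any equidistributed sequence, and let $\Sigma_k$ be any surface of least $g$-area in the homotopy class given by $\Pi_k$. Then the area measure of $\Sigma_k$, lifted to $SM$ and divided by the least $g_h$-area in that class, converges weakly to $V_g'$.

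In particular, the ratio of the least $g$-area to the least $g_h$-area converges, and its limit does not depend on the sequence.
\end{thm}

The measure $V'_g$ is built like $V_g$, but from least area planes. These minimize only among discs, and we have no upper bound for their area in a ball. The main work is to exclude multiple sheets and concentration of area, which we do by counting genus. A version for minimizers in all dimensions is Proposition \ref{closed}.

The exceptions in the above results cannot be removed.

\begin{prop}[Sharpness]\label{sharp}
There is a non-empty $C^0$-open set of metrics for which the exceptional set contains a whole graph $r=f(p)$, $p\in S^n$, and the projection of $V_g$ to $M$ does not have full support. Moreover, every given ball is exceptional for some metric.
\end{prop}

\begin{remark}
Deducing uniqueness from an ordering and countability is an old idea. It appears in \cite{S1}, and for least area planes of the hyperbolic metric in \cite{cos}. The use of semi-continuity to spread uniqueness along dense orbits is also taken from \cite{S1}. The Morse Lemma in Section \ref{s2} is known \cite{gromov,BL}; we include a short proof of the case we need.
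\end{remark}

{\bf Structure of this paper.} Section \ref{s2} contains an exchange lemma and the Morse Lemma. In Section \ref{s3} we order the minimizers and prove Theorem \ref{unique} and Theorem \ref{plateau} (1), (2). Section \ref{s4} brings in homogeneous dynamics and treats the width. Closed surfaces are the subject of Section \ref{s5}. Appendix \ref{app} proves Proposition \ref{sharp}.

\section{Minimizers}\label{s2}

Fix $c_g\geq1$ with $c_g^{-2}g_h\leq g\leq c_g^2g_h$. We write $\Per(E;U)$ for the $g$-perimeter of $E$ in $U$, and $\Per_h$ for the hyperbolic perimeter. Thus a set $E$ of locally finite perimeter is a minimizer if $\Per(E;U)\leq\Per(E';U)$ whenever $U$ is bounded and open and $E\triangle E'\Subset U$. Complements of minimizers are minimizers. Sets are identified up to null sets. We use the following standard facts, cf.\ \cite{maggi,simon}.

\begin{enumerate}
\item[(F1)] A minimizer can be taken equal to the interior of its closure. There are $c,C>0$, depending only on $n$ and $c_g$, such that for $x\in\partial E$ and $r\leq1$ the ball $U$ of radius $r$ about $x$ satisfies
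\[ \vol_h(U\cap E),\ \vol_h(U-E)\geq cr^{n+1},\qquad cr^n\leq\Per(E;U)\leq Cr^n. \]
These estimates are local.
\item[(F2)] Let $g_k\to g$ uniformly, and let $E_k$ minimize the $g_k$-perimeter in open sets exhausting $X$. Then a subsequence converges in $L^1_{loc}$ to a $g$-minimizer $E$. Along it, $V_{E_k}\to V_E$ vaguely, and $\partial E_k\to\partial E$ locally in the Hausdorff sense.
\item[(F3)] The boundary of a minimizer is a smooth minimal hypersurface outside a closed set of dimension at most $n-7$.
\item[(F4)] For all sets $A,E$ of locally finite perimeter and all open $U$,
\[ \Per(A\cap E;U)+\Per(A\cup E;U)\leq\Per(A;U)+\Per(E;U). \]
\end{enumerate}

The next lemma replaces the fact that minimal geodesics cannot cross twice.

\begin{lemma}\label{exchange}
Let $E$ be a minimizer, let $A$ have locally finite perimeter, and let $E-A\Subset U$ with $U$ bounded and open. Then $\Per(A\cup E;U)\leq\Per(A;U)$, with equality only if $E\subset A$. In particular, if $A$ is a minimizer, then $E\subset A$.
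\end{lemma}

\begin{proof}
The set $E':=A\cap E$ is a competitor for $E$, so (F4) gives the inequality. In case of equality, $E'$ is a minimizer which agrees with $E$ outside a bounded set. We show that $E'=E$.

Let $Z$ be the union of the two singular sets, and let $N$ be a component of $\partial E-Z$. The set $Z$ has vanishing $(n-1)$-dimensional measure. By the upper area bound in (F1) and a cut-off near $Z$, the current defined by $N$ has no boundary.

Suppose that $N$ is bounded. Then there is a compactly supported $BV$ function $f$ such that $Df$ is the restriction of $D\chi_E$ to $N$. On a large ball, the total variation of $\chi_E-f$ is that of $\chi_E$ minus $\area N$. By the coarea formula, some set $\{\chi_E-f>t\}$ with $0<t<1$ is a competitor with smaller perimeter, which is impossible.

Hence $N$ is unbounded, and the open subset $N_0\subset N$ of points near which $E=E'$ is non-empty. At a limit point $x\in N$ of $N_0$, both boundaries are smooth and have the same outer normal. They are graphs of two solutions of the minimal surface equation, whose difference vanishes to infinite order at $x$. Unique continuation \cite{aron} gives $x\in N_0$. Thus $N_0=N$.

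The same argument applies to the components of $\partial E'-Z$. Therefore $D\chi_E=D\chi_{E'}$, and so $E=E'$.
\end{proof}

\subsection{The Morse Lemma and spheres at infinity}

\begin{thm}[Morse Lemma]\label{morse}
There is $D=D(n,c_g)$ with the following property. If a minimizer $E$ spans $\Omega$ and $B\in\B$, then $\{\rho_B>D\}$ is contained in $E$ when $B\subset\Omega$, and is disjoint from $E$ when $B\cap\overline\Omega=\emptyset$. Moreover, $\M(B)\neq\emptyset$ for all $B\in\B$.
\end{thm}

\begin{proof}
Write $H=H_B$ and $\rho=\rho_B$. First consider any set $E$ of locally finite perimeter such that
\begin{equation}\label{outward}
\text{$H-E$ is bounded, and adding subsets of $H$ to $E$ never lowers $\Per$.}
\end{equation}
Fix $o\in P_B$ and put $r(x):=d_h(o,\pi_Bx)$. Since $g_h=d\rho^2+\cosh^2\!\rho\; g_{P_B}$, we have $|\nabla r|=1/\cosh\rho$. For $s,t>0$ let $W:=\{r<s,\ \rho>t\}$.

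For almost all $(s,t)$, comparison with $E\cup W$ gives $\Per(E;W)\leq\area_g(\partial W-E)$. Bounded sets in $X$ satisfy $n\vol_h\leq\Per_h$. Applied to $W-E$, this gives
\[ \vol_h(W-E)\leq C_1\area_h(\partial W-E),\qquad C_1=C_1(n,c_g). \]
Multiply by $ne^{-ns}$ and integrate over $s$. By the coarea formula, the function
\[ m(t):=\int_{\{\rho>t\}-E}e^{-nr}\,d\vol_h \]
satisfies, for almost all $t$,
\[ m\leq C_1\Big(-m'+\frac{n\,m}{\cosh t}\Big),\qquad -m'\leq\cosh^n t\int_{P_B}e^{-nr}. \]
The last integral is finite, because $P_B$ has volume growth rate $n-1$. Once $\cosh t\geq2nC_1$, we have $m\leq-2C_1m'$. This bounds $m$ at a fixed time and then forces exponential decay. Thus
\begin{equation}\label{decay}
m(t)\leq C_2e^{-t/C_2}\quad\text{for }t\geq C_2,\qquad C_2=C_2(n,c_g).
\end{equation}

Suppose that a minimizer satisfies \eqref{decay} for every $o$. Let $x\notin E$ with $\rho(x)\geq C_2+1$, and take $o=\pi_Bx$. Then (F1) gives $m(\rho(x)-1)\geq ce^{-n}$. So $\rho(x)$ is bounded by a constant $D$.

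If $E$ is a minimizer spanning $\Omega$ and $\overline B\subset\Omega$, then \eqref{outward} holds. The first claim follows by exhausting $B$ with smaller balls, and by passing to complements.

For existence, minimize $\Per$ among the sets which agree with $H$ outside the ball of radius $k$ about the origin. The solutions satisfy \eqref{outward}, and their complements satisfy it for the opposite half-space. The estimates \eqref{decay} pass to a limit provided by (F2), so this limit lies in $\M(B)$.
\end{proof}

Thus $\M(B)$ consists exactly of the minimizers with
\begin{equation}\label{slab}
\{\rho_B>D\}\subset E\subset\{\rho_B\geq-D\}.
\end{equation}
By (F2), if $B_k\to B$ and $E_k\in\M(B_k)$, then a subsequence of $E_k$ converges to an element of $\M(B)$. This remains true if the metric varies and converges. It follows that the natural map $\M\to\B$ is continuous and proper.

\section{Ordered minimizers}\label{s3}

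If $\overline B\subset B'$, then $\{\rho_B\geq-D\}\cap\{\rho_{B'}\leq D\}$ is bounded. Lemma \ref{exchange} and \eqref{slab} give
\begin{equation}\label{order}
\overline B\subset B',\quad E\in\M(B),\quad E'\in\M(B')\qquad\Longrightarrow\qquad E\subset E'.
\end{equation}

\begin{proof}[Proof of Lemma \ref{bounding}]
Let $B=B(p,r)$, and choose $E_k\in\M(B(p,r_k))$ with $r_k\uparrow r$ strictly. By \eqref{order}, the $E_k$ increase and are contained in every element of $\M(B)$. Their limit is $E_B^0$. Using $r_k\downarrow r$ we obtain $E^1_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
If $B$ is exceptional, then $\Gap(B)$ is open and non-empty. So the exceptional set is the union of the sets $W_x:=\{B:x\in\Gap(B)\}$, where $x$ runs through a countable dense subset of $X$.

If $r'-r$ exceeds the spherical distance from $p$ to $p'$, then $\overline{B(p,r)}\subset B(p',r')$. By \eqref{order} the two gaps are then disjoint. Hence $W_x$ is the graph of a $1$-Lipschitz function on a subset of $S^n$, and such a function extends to $S^n$.
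\end{proof}

The map $B\mapsto E_B$ is continuous on the non-exceptional set. By (F1) and \eqref{slab}, the measure $V_g$ is well defined, finite and non-zero. For $g=g_h$ we have $\M(B)=\{H_B\}$, so $V_{g_h}$ is the Liouville probability measure.

\subsection{The mean area}

The boundary of a large ball in $P_B$ is comparable to its volume. So minimality of the mean area does not follow by comparing over large balls. We use the minimizers of smaller balls as barriers instead.

\begin{proof}[Proof of Theorem \ref{plateau} (1)]
Let $(A_B)$ be a family of finite mean area, with constant $L\geq D$. Fix $B_1\in\B$, $E_1\in\M(B_1)$ and a compact set $O\subset\B$ of balls containing $\overline{B_1}$. We claim that the family
\begin{equation}\label{enlarge}
A_B\ \cup\ \bigcup\{\tau E_1:\tau\in\Gamma,\ B\in\tau O\}
\end{equation}
has no larger mean area than $(A_B)$. By \eqref{slab}, it has the same constant $L$.

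There is a bounded open set $U$ which compactly contains $E_1\cap\{\rho_B\leq L\}$ for all $B\in O$. As $\Gamma$ is residually finite, it has a normal subgroup $\Gamma'$ of finite index under which the translates of $U$ are disjoint. For $\Gamma'$-invariant families, define the mean area in $X/\Gamma'$ and divide by the index.

We add the sets $\tau E_1$ in \eqref{enlarge} one coset $\tau_0\Gamma'$ at a time. In one such step, the modifications take place in the disjoint $\Gamma'$-translates of $\tau_0(O\times U)$. If $(A'_B)$ is the family before the step, then the mean area changes by
\[ \frac1{[\Gamma:\Gamma']}\int_{\tau_0O}\Big(\Per(A'_B\cup\tau_0E_1;\tau_0U)-\Per(A'_B;\tau_0U)\Big)\,d\lambda(B). \]
By Lemma \ref{exchange} this is non-positive, and it vanishes only if almost no slice changes. This proves the claim.

Now perform \eqref{enlarge} successively for countably many pairs $(B_1,O)$. Let $B_1$ run through a dense subset of $\B$, and let the sets $O$ exhaust $\{B:\overline{B_1}\subset B\}$. The slices increase to $A_B\cup E_B^0$. By lower semi-continuity of the perimeter and Fatou's lemma, the mean area does not increase in the limit.

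Applying the same procedure to complements, we arrive at the family $(A_B\cup E_B^0)\cap E_B^1$. By Theorem \ref{unique}, this is $E_B$ for almost all $B$, which proves the inequality. In case of equality no step lowers the mean area, so almost no slice is ever changed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plateau} (2)]
Let $g_k\to g$ uniformly. Almost every $B$ is non-exceptional for all these metrics, and for such $B$ the measures $V_{E_B}$ converge by (F2). Dominated convergence gives $V_{g_k}\to V_g$.

Let $J_t(v)$ be the ratio of the $g_t$-area element to the $g_0$-area element on $v^\perp$. The minimizers of either metric form a family which competes for the other. So part (1) gives
\[ \int(1-J_t^{-1})\,dV_{g_t}\leq\A(g_t)-\A(g_0)\leq\int(J_t-1)\,dV_{g_0}. \]
Divide by $t$ and let $t\to0$.
\end{proof}

\section{The width of spheres}\label{s4}

The stabilizer of a ball in $SO_0(n+1,1)$ is $SO_0(n,1)$. It is a maximal connected subgroup, and it is generated by unipotent elements because $n\geq2$. We need the following consequences.

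\begin{thm}[Ratner, Shah, Mozes]\label{ratner}\
\begin{enumerate}
\item There are at most countably many periodic balls. Every other ball has a dense $\Gamma$-orbit in $\B$ \cite{ratner2,shah1}.
\item Every $\Gamma$-invariant Radon measure on $\B$ is the sum of a multiple of $\lambda$ and a measure carried by the periodic balls \cite{ratner1}.
\item Lift the normalized volume of $D_R\subset P_B$ by the outer normal, and project it to $SM$. As $R\to\infty$, it converges to the Liouville measure if $B$ is not periodic. If $B$ is periodic, it converges to the uniform probability measure $\sigma_B$ on the outer normals of the closed hypersurface \cite{shah2}.
\item If the $B_k$ are periodic and lie in distinct $\Gamma$-orbits, then $\sigma_{B_k}$ converges to the Liouville measure \cite{MS}.
\end{enumerate}
\end{thm}

We transfer these statements by means of semi-continuous functions on $SM$. Fix $\e>0$ and a continuous $\chi\geq0$ supported in $[0,\e)$, such that $\chi(d_h(y,\cdot))$ has integral one over a hyperplane through $y$. Let $f\geq0$ be a continuous function on $SM$. For $v\in SX$ with base point $y$, for $B=B(v)$ and for $E\in\M(B)$, set
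\begin{align*}
\Phi(v,E)&:=\int f(\nu)\,\chi(d_h(y,\pi_Bx))\,dV_E(x,\nu),\\
\Psi(v)&:=\int_{\Gap(B)}\chi(d_h(y,\pi_Bx))\,d\vol_h(x).
\end{align*}
Let $\Phi^+(v)$ and $\Phi^-(v)$ be the maximum and the minimum of $\Phi(v,\cdot)$ on $\M(B)$.

\begin{lemma}\label{semi}
The functions $\Phi^\pm$ and $\Psi$ are bounded and descend to $SM$. The functions $\Phi^+$, $-\Phi^-$ and $\Psi$ are upper semi-continuous. For the Liouville measure we have $\int\Psi=0$ and $\int\Phi^\pm=\int f\,dV_g$.
\end{lemma}

\begin{proof}
By \eqref{slab}, only points $x$ within distance $D+\e$ of $y$ contribute. So boundedness follows from (F1), and semi-continuity of $\Phi^\pm$ from (F2). If $B_k\to B$, then any limits of $E^0_{B_k}$ and $E^1_{B_k}$ lie between $E^0_B$ and $E^1_B$. This gives the semi-continuity of $\Psi$.

By Theorem \ref{unique}, $\Psi=0$ and $\Phi^+=\Phi^-$ almost everywhere. Choose $0\leq\varphi\in C_c(X)$ with $\sum_\tau\varphi\circ\tau=1$. Then
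\[ \int\Phi^\pm=\int_\B\int_{P_B}\int\varphi(y)f(\nu)\,\chi(d_h(y,\pi_Bx))\,dV_{E_B}(x,\nu)\,dy\,d\lambda(B). \]
Apart from $\varphi(y)$, everything here is $\Gamma$-invariant, so we may replace $\varphi(y)$ by $\varphi(x)$. Integrating over $y$ then gives $\int f\,dV_g$.
\end{proof}

\subsection{Non-periodic spheres}

\begin{proof}[Proof of Theorem \ref{nonperiodic}]
Let $\nu_y$ be the outer normal of $H_B$ at $y\in P_B$. Fubini's theorem gives
\begin{gather}
\vol_h(\Gap(B)\cap Z_R)\leq\int_{D_{R+\e}}\Psi(\nu_y)\,dy,\label{gapbound}\\
\int_{D_{R-\e}}\Phi^-(\nu_y)\,dy\leq\int_{Z_R}f\,dV_E\leq\int_{D_{R+\e}}\Phi^+(\nu_y)\,dy.\notag
\end{gather}
Note that $\vol D_{R\pm\e}/\vol D_R\to e^{\pm(n-1)\e}$. Theorem \ref{ratner} (3) and Lemma \ref{semi} now show that $w(B)=0$. They also show that all limit points of $\int_{Z_R}f\,dV_E/\vol D_R$ lie between the two numbers $e^{\pm(n-1)\e}\int f\,dV_g$. Letting $\e\to0$ proves (2).

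For (3), let $B'$ be non-exceptional and choose $\tau_k\in\Gamma$ with $\tau_kB\to B'$. Then $\tau_kE\to E_{B'}$, so the closure of $\Gamma E$ contains $\M_*$. By Theorem \ref{unique}, the radii $r_k$ in the proof of Lemma \ref{bounding} can be chosen non-exceptional. Hence the bounding minimizers lie in the closed invariant set $\M_*$.
\end{proof}

\subsection{Periodic spheres and invariant measures}

\begin{proof}[Proof of Proposition \ref{periodic}]
The open set $\Gap(B)$ is invariant under the stabilizer of $B$. If this group acts cocompactly on $P_B$, then a non-empty gap has positive width.

For periodic $B$, \eqref{gapbound} and Theorem \ref{ratner} (3) give $w(B)\leq e^{(n-1)\e}\int\Psi\,d\sigma_B$. By Theorem \ref{ratner} (4) and Lemma \ref{semi}, this tends to zero along any sequence of distinct orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plateau} (3)]
Remove the part of the measure which lies over the periodic balls. The map $\M\to\B$ is proper, so by Theorem \ref{ratner} (2) the rest projects to a multiple of $\lambda$. By Theorem \ref{unique}, $\lambda$ has only one lift to $\M$.
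\end{proof}

\section{Closed surfaces}\label{s5}

Normalized quasiconformal maps form a normal family, and $1$-quasiconformal maps of $S^n$ are M\"obius \cite{vaisala}. Therefore $\Q$ is locally compact, and the $\Omega\in\Q$ whose hull meets a given compact subset of $X$ form a relatively compact set. Indeed, their boundaries are connected and have diameter bounded below, so the maps can be normalized at three points of the equator. Moreover, if $K_k\to1$, then every limit in $\Q$ of translates $\tau_k\Omega_k$ is a round ball.

\begin{lemma}\label{automatic}
If there are no periodic balls, then every sequence of $K_k$-quasi-Fuchsian subgroups with $K_k\to1$ is equidistributed.
\end{lemma}

\begin{proof}
Choose $0\leq\psi\in C_c(\Q)$ such that the $\Gamma$-translates of $\{\psi>1\}$ cover $\Q$. Define $a_k$ by $\int\psi\,d\lambda_k=\int\psi\,d\lambda$. By invariance, the $\lambda_k$ are locally uniformly bounded. Every limit is invariant and supported in $\B$, so it equals $\lambda$ by Theorem \ref{ratner} (2).
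\end{proof}

From now on $(\Pi_k,\Omega_k)$ is equidistributed. Given functions $\phi_k:\Gamma/\Pi_k\to[0,\infty)$, let $\underline\phi(B)$ and $\overline\phi(B)$ be the lower and upper limits of $\phi_k(\tau)$ as $k\to\infty$ and $\tau\Omega_k\to B$. Call $(\phi_k)$ \emph{bounded} if the $\phi_k$ are uniformly bounded and vanish unless $\tau\Omega_k$ lies in a fixed compact set.

\begin{lemma}\label{fatou}
We have $\liminf_k a_k^{-1}\sum_\tau\phi_k(\tau)\geq\int\underline\phi\,d\lambda$. If $(\phi_k)$ is bounded, then also $\limsup_k a_k^{-1}\sum_\tau\phi_k(\tau)\leq\int\overline\phi\,d\lambda$.
\end{lemma}

\begin{proof}
Let $\psi_j:\Q\to[0,\infty]$ be the largest lower semi-continuous function with $\psi_j(\tau\Omega_k)\leq\phi_k(\tau)$ for all $\tau$ and all $k\geq j$. The lower limit is at least $\int\psi_j\,d\lambda$, and $\psi_j$ increases to $\underline\phi$ on $\B$.

For the second claim, apply the first to $\psi(\tau\Omega_k)-\phi_k(\tau)$, where $\psi\in C_c(\Q)$ is large enough to make this non-negative.
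\end{proof}

\begin{prop}\label{closed}
Let $E_k$ be $\Pi_k$-invariant minimizers spanning $\Omega_k$. Then the area measure of $\partial E_k/\Pi_k$, lifted to $SM$ and divided by $a_k$, converges to $V_g$.
\end{prop}

\begin{proof}
For $0\leq f\in C_c(SX)$ put $\phi_k(\tau):=\int f\,dV_{\tau E_k}$. By Theorem \ref{morse}, $\partial E_k$ lies within distance $D$ of $\Hull(\Omega_k)$. Together with (F1), this shows that $(\phi_k)$ is bounded.

If $\tau_k\Omega_k\to B$, then by Theorem \ref{morse} every limit of $\tau_kE_k$ satisfies \eqref{slab}. So $\underline\phi(B)=\overline\phi(B)=\int f\,dV_{E_B}$ for non-exceptional $B$. Now apply Lemma \ref{fatou}.
\end{proof}

For example, by Theorem \ref{ratner} (4), this applies to the bounding minimizers of any sequence of periodic balls in distinct orbits.

\subsection{Least area planes}

For the rest of this section $n=2$. A \emph{least area plane} is a properly embedded plane $Q\subset X$ in which every compact disc has least $g$-area among discs with the same boundary. It \emph{spans} $\Omega$ if one of the two components of $X-Q$ does. We call this component the \emph{inside}. Let $\delta_Q$ be the signed $d_h$-distance to $Q$, positive on the inside, and let $V_Q$ be the lifted area measure. We use the following known results.

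\begin{enumerate}
\item[(P1)] There is $D'=D'(g)$ such that every $B\in\B$ is spanned by a least area plane lying within distance $D'$ of $P_B$. Existence is due to Soma \cite{soma}, and the uniform bound to Gabai \cite{gabai}.
\item[(P2)] Two least area planes with compact intersection are disjoint. This is the exchange argument of \cite{MY,FHS}.
\item[(P3)] The second fundamental forms of least area planes are uniformly bounded \cite{schoen}.
\item[(P4)] The homotopy class of a quasi-Fuchsian group $(\Pi,\Omega)$ contains a surface of least area \cite{SY}. Any such surface lifts to an embedded surface $\Sigma\subset X/\Pi$, and it remains of least area in finite covers \cite{FHS}. By residual finiteness, its preimage in $X$ is a least area plane, which spans $\Omega$.
\end{enumerate}

Let $Q,Q'$ span $\Omega,\Omega'\in\Q$ with $\overline\Omega\subset\Omega'$. By (P2) they are disjoint, so their insides are nested, and $\delta_Q\leq\delta_{Q'}$. Comparing with the planes in (P1), we see that Theorem \ref{morse} holds for the insides of least area planes, with $D'$ in place of $D$.

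\begin{lemma}\label{planes}
Outside countably many $1$-Lipschitz graphs, every $B\in\B$ is spanned by a unique least area plane $Q_B$, and has the following property. If the $Q_k$ are least area planes spanning domains which converge to $B$ in $\Q$, then $\delta_{Q_k}\to\delta_{Q_B}$ locally uniformly.
\end{lemma}

\begin{proof}
Let $\delta^-_B$ be the supremum of $\delta_Q$ over the planes spanning balls $B'$ with $\overline{B'}\subset B$. Let $\delta^+_B$ be the infimum over the planes spanning balls $B'\supset\overline B$. These functions are $1$-Lipschitz, and
\[ \delta_B^-\leq\liminf\delta_{Q_k}\leq\limsup\delta_{Q_k}\leq\delta^+_B. \]
If $\overline B\subset B'$, then $\delta_B^+\leq\delta_{B'}^-$. So for $x\in X$ and $t\in\R$, the set of balls with $\delta^-_B(x)<t<\delta_B^+(x)$ lies on a $1$-Lipschitz graph, as in Theorem \ref{unique}. Let $x$ and $t$ run through countable dense sets. Off the resulting graphs we have $\delta^-_B=\delta^+_B$.
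\end{proof}

Call the balls in Lemma \ref{planes} \emph{regular}. In the situation of the lemma, $Q_k\to Q_B$ locally in the Hausdorff sense. Let $\Delta\subset Q_B$ be a compact disc, and let $T\cong\Delta\times[-\eta,\eta]$ be a thin normal neighborhood with $T\cap Q_B=\Delta$. By (P3) the tangent planes converge as well, so $Q_k\cap T\to\Delta$ is a covering for large $k$. Hence
\begin{equation}\label{sheets}
\begin{gathered}
\text{$Q_k\cap T$ is a non-empty finite union of disjoint graphs over $\Delta$,}\\
\text{whose $C^1$ norms tend to zero uniformly.}
\end{gathered}
\end{equation}
In particular, for $0\leq f\in C_c(SX)$ the function $B\mapsto\int f\,dV_{Q_B}$ is lower semi-continuous on the regular balls. We define $V'_g$ as the measure on $SM$ induced by $\int V_{Q_B}\,d\lambda(B)$. Its finiteness will follow below.

\subsection{Proof of Theorem \ref{surfaces}}

We have no bound for the number of graphs in \eqref{sheets}, and no information near balls which are not regular. We will select one sheet and show that it carries almost all of the homology of $\Sigma_k$. The remainder is then small, by the following lemma. Constants $C$ do not depend on $k$.

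\begin{lemma}\label{iso}
Let $\Sigma$ be as in {\rm(P4)}, and let $S\subset\Sigma$ be a compact smooth subsurface. Then
\[ \area S\leq C(\length\partial S+\genus S), \]
where the genus is summed over the components, and $C=C(g)$.
\end{lemma}

\begin{proof}
A null-homotopic component of $\partial S$ bounds a disc in $\Sigma$. Its area is at most $C$ times its boundary length, by minimality and the linear isoperimetric inequality in $X$. The maximal such discs are disjoint. Add each of them to $S$ if $S$ adjoins it from outside, and remove it otherwise. This changes the area by at most $C\length\partial S$, and it does not increase the genus.

So we may assume that all boundary curves are essential. Their lengths are then bounded below by the systole of $M$. Divide $\partial S$ into at most $C\length\partial S$ arcs of length at most one. Extend this to a triangulation (a $\Delta$-complex) without interior vertices, using a single vertex if $S$ is closed. By Euler's formula there are at most $C(\length\partial S+\genus S)$ triangles.

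Straighten the triangles in the metric $g_h$, and fill in the bigons between the boundary arcs and their chords. Each piece has bounded area. As $M$ is aspherical, the new map is homotopic to the old one relative to $\partial S$. The claim follows from the minimality of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
Write $\Sigma_k=Q_k/\Pi_k$ as in (P4). Let $\mu_k$ be its lifted area measure on $SM$, divided by $a_k$. It suffices to show that $\mu_k\to V'_g$ and that the limit is finite. Indeed, for $g=g_h$ we have $Q_B=P_B$, so this case shows that $a_k$ is asymptotic to the least hyperbolic area.

By \eqref{sheets} and the first part of Lemma \ref{fatou},
\begin{equation}\label{lower}
\liminf_k\int f\,d\mu_k\geq\int f\,dV'_g\qquad\text{for }0\leq f\in C(SM).
\end{equation}

\emph{Step 1: marked points.} Fix $\e>0$ smaller than the injectivity radius of $g_h$. Let $Y_k$ be a maximal $\Pi_k$-invariant $\e$-separated subset of $\Hull(\Omega_k)$. Join two of its points by an edge if their distance is at most $3\e$. The hull is connected, so the resulting graph $G_k$ is connected, and $\Pi_k$ acts freely on it.

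For large $k$, the ball of radius $D'+3$ about any $y\in Y_k$ contains a point with $\delta_{Q_k}\geq1$ and a point with $\delta_{Q_k}<0$. Otherwise, translate a sequence of bad points into a compact set. Along a subsequence, the domains converge to a ball $B$ and the points converge to a point of $P_B$. This contradicts the Morse Lemma for least area planes.

Choose such a point $q(y)$ with $\delta_{Q_k}(q(y))\geq1$, and a point $s(y)\in Q_k$ which is $d_h$-nearest to $q(y)$. Make both choices $\Pi_k$-equivariantly. Then $d_h(y,s(y))\leq C$. Let $F_k^L\subset Q_k$ be the union of the closed intrinsic balls of radius $L$ about the points $s(y)$.

\emph{Step 2: the marked points lie on one sheet.} Suppose that $\tau_k\Omega_k\to B$ with $B$ regular, and let $K\subset X$ be compact. Choose a disc $\Delta\subset Q_B$ containing $Q_B\cap K$ in its interior, and choose $T$ as above. Among the graphs forming $\tau_kQ_k\cap T$, call the one nearest to the inside of $Q_B$ the \emph{first sheet}. We claim that for large $k$, all points $\tau_ks(y)$ in $K$ lie on the first sheet.

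Take any sequence $\tau_ks(y_k)\in K$. Along a subsequence, $\tau_kq(y_k)\to q$ and $\tau_ks(y_k)\to s$. By Lemma \ref{planes}, $\delta_{Q_B}(q)\geq1$, and $s$ is a point of $Q_B$ nearest to $q$. So the segment from $q$ to $s$ arrives at $\Delta$ perpendicularly from the inside. For large $k$, a final piece of fixed length of the segment from $\tau_kq(y_k)$ to $\tau_ks(y_k)$ therefore lies in $T$, and it starts on the inner side of all the graphs. It does not meet $\tau_kQ_k$ before its endpoint. So this endpoint is on the first sheet, which proves the claim.

We draw two conclusions. Let $0\leq f\in C_c(SX)$, fix $L$, and let $\phi_k(\tau)$ be the integral of $f$ over $\tau F_k^L$. Only boundedly many balls contribute, and each has bounded area by (P3). So $(\phi_k)$ is bounded. If $K$ and $\Delta$ are large enough, all contributing balls eventually lie in the first sheet. Hence $\overline\phi(B)\leq\int f\,dV_{Q_B}$ for regular $B$. Let $\mu_k^L$ be the part of $\mu_k$ coming from $F^L_k/\Pi_k$. Lemma \ref{fatou} gives
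\begin{equation}\label{upper}
\limsup_k\int f\,d\mu^L_k\leq\int f\,dV'_g\qquad\text{for }0\leq f\in C(SM).
\end{equation}

Next, call an edge $yy'$ of $G_k$ \emph{$L$-long} if the distance from $s(y)$ to $s(y')$ in $Q_k$ exceeds $L$. Let $e_k(L)$ be the number of $L$-long edges of $G_k/\Pi_k$. Let $\phi^L_k(\tau)$ count the $L$-long edges of $\tau G_k$ which have a vertex in a fixed compact fundamental set for $\Gamma$. This sequence is bounded, uniformly in $L$, and $e_k(L)\leq\sum_\tau\phi^L_k(\tau)$.

For regular $B$, the marked points of all these edges eventually lie on one graph over a disc which depends only on $B$. So $\overline{\phi^L}(B)=0$ for large $L$. Lemma \ref{fatou} and dominated convergence give
\begin{equation}\label{long}
\lim_{L\to\infty}\ \limsup_k\ e_k(L)/a_k=0.
\end{equation}
Counting all edges in the same way shows that $G_k/\Pi_k$ has at most $Ca_k$ edges.

\emph{Step 3: the genus count.} We use homology with real coefficients. Since $G_k$ is connected, the natural map
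\[ H_1(G_k/\Pi_k)\to H_1(\Pi_k)=H_1(\Sigma_k) \]
is onto. In particular $\genus\Sigma_k\leq Ca_k$, and Lemma \ref{iso} gives $\area\Sigma_k\leq Ca_k$. By \eqref{lower}, $V'_g$ is finite.

Deleting the $L$-long edges lowers the dimension of the image of this map by at most $e_k(L)$. The map $s$ extends to an equivariant map from the remaining subgraph of $G_k$ to $F_k^L$. So the image of $H_1(F^L_k/\Pi_k)$ in $H_1(\Sigma_k)$ has codimension at most $e_k(L)$.

A subsurface $S$ disjoint from $F^L_k/\Pi_k$ carries a subspace of $H_1(\Sigma_k)$ of dimension $2\genus S$. This subspace is orthogonal to that image for the intersection form. The form is non-degenerate, so
\[ 2\genus S\leq e_k(L). \]

\emph{Step 4: the remainder.} Let $u$ be a smooth function on $\Sigma_k$ with $|\nabla u|\leq2$ which differs by at most $1/2$ from the distance to the marked points. Let $J\geq1$. By the coarea formula and Sard's theorem, there is a regular value $t\in(L+1,L+J+1)$ with $\length\{u=t\}\leq Ca_k/J$.

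The subsurface $S=\{u\geq t\}$ is disjoint from $F_k^L/\Pi_k$, and it contains the complement of $F_k^{L+J+2}/\Pi_k$. By Step 3 and Lemma \ref{iso}, the total mass of $\mu_k-\mu_k^{L+J+2}$ is at most
\[ C\big(1/J+e_k(L)/a_k\big), \]
with $C$ independent of $L$ and $J$. Apply \eqref{upper} with $L+J+2$ in place of $L$, and then let $L,J\to\infty$. By \eqref{long}, we obtain $\limsup_k\int f\,d\mu_k\leq\int f\,dV'_g$. Together with \eqref{lower}, this completes the proof.
\end{proof}

\appendix

\section{Metrics with gaps}\label{app}

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix $r_0>0$ such that $4r_0$ is smaller than $1$ and than the injectivity radius of $g_h$. For $x\in X$, let $U_j$ be the hyperbolic ball of radius $jr_0$ about $x$. Let $g_x=\varphi^2g_h$, where $\varphi\geq1$ is $\Gamma$-invariant and is given near $x$ by a fixed radial profile. We take $\varphi$ equal to a large constant $N$ on $U_2$, and equal to $1$ outside $\Gamma U_3$.

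Consider any metric within a factor $2$ of $g_x$, and a minimizer $E$ for it. Comparison with $E\cup U_3$ shows that $\Per(E;U_2)\leq C$. If $\partial E$ meets $U_1$, then the local estimate (F1), after rescaling the metric, gives $\Per(E;U_2)\geq cN^n$. Both constants are independent of $N$. So for large $N$, every minimizer either contains $U_1$ or is disjoint from it. In particular, $V_g$ vanishes over $U_1$.

Fix $p\in S^n$. The set $E^0_{B(p,r)}$ increases with $r$. By \eqref{slab}, it misses $U_1$ for small $r$ and contains $U_1$ for $r$ near $\pi$. At the transition value $r=f(p)$, the construction in Lemma \ref{bounding} gives $U_1\subset\Gap(B(p,r))$. So $W_x$ is a graph over all of $S^n$.

Finally, fix $B$, and move $x$ along a geodesic perpendicular to $P_B$. Consider the set of $x$ for which some $g_x$-minimizer spanning $B$ contains $U_1$, and the set of $x$ for which some such minimizer misses $U_1$. These two sets cover the geodesic. They are closed by (F2), and non-empty by \eqref{slab}, since $D$ does not depend on $x$. Hence they have a common point $x$, and $B$ is exceptional for $g_x$.
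\end{proof}

\end{document}
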